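\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\OO}{\mathcal O}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}\newcommand{\cF}{\mathcal F}
\newcommand{\Gal}{\operatorname{Gal}}\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\SU}{\mathrm{SU}}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[The 8 case in every prime power order]{The 8 case of Sylvester's conjecture for characters of every prime power order}
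\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\equiv2\pmod 3$ be prime and let $H_p$ be the ring class field of conductor $p$ of $\Q(\sqrt{-3})$. The 8 case of Sylvester's conjecture, proved by Burungale--Tian and again by Yin, says that the Fermat cubic gains a point of infinite order for each cubic character of $H_p$. We prove this for every nontrivial character of prime power order, and we show that the twisted $L$-function has a simple zero. So for every prime power $n$ dividing $(p+1)/3$, the Fermat cubic has rank exactly $n-1$ over the real subfield of $H_p$ of degree $n$. For characters of order $6$ the zero need not be simple. We also prove a version for all CM elliptic curves over $\Q$. The main tool is a factorization of CM points, which is proved on a Picard modular surface.
\end{abstract}

\maketitle

\section{Introduction}

For $a\in\Q^\times$ consider the elliptic curve
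\[
E_a:\quad y^2=x^3+\frac{a^2}{4}.
\]
It is isogenous to $x^3+y^3=a$, and an odd prime $p$ is a sum of two rational cubes exactly when $E_p(\Q)$ is infinite. Sylvester's conjecture says that this happens whenever $p\equiv4,7,8\pmod9$. After an announcement of Elkies and partial results of Dasgupta and Voight \cite{DV}, the classes $4,7$ were settled by Yin \cite{Yin47} and the class $8$ by Burungale and Tian \cite{BT}. Yin \cite{Yin} then found a short proof for the class $8$, which is our starting point. The conjecture also follows from the Selmer converse for elliptic curves over $\Q$ announced by OpenAI \cite{OA}; see \cite{BTnotes}.

The class $8$ is the first case of a wider question. Let $K=\Q(\sqrt{-3})$ and let $\psi$ be the Hecke character of $E_1$. For $p\equiv2\pmod3$ the ring class field $H_p$ is cyclic of degree $(p+1)/3$ over $K$. It has cubic characters $\chi$ exactly when $p\equiv8\pmod9$, and the two functions $L(\psi\chi,s)$ are then those of $E_p$ and $E_{p^2}$. What happens for the other characters of $H_p$?

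We prove that $L(\psi\chi,s)$ has a simple zero for every $p$ and every $\chi\ne1$ whose order is a power of a prime $\ell$ (Theorem \ref{thm:main}). There is no condition on $\ell$, and the statement fails for order $6$. For any CM curve over $\Q$, and any ring class twist of it with nonzero central value, we bound the exceptions in terms of that value, uniformly in $p$, at all odd $\ell$ prime to the conductors (Theorem \ref{thm:general}).

For prime power order greater than $3$, the character $\psi\chi$ belongs to an abelian variety of dimension greater than one, so the theorem of \cite{OA} does not cover it. Lower bounds for Selmer ranks in such dihedral fields are the subject of \cite{MR,CL}. Rohrlich's method treats all but finitely many characters of a fixed anticyclotomic tower \cite{Roh,LX}. For $\ell$ split in $K$ there are converse theorems for Hecke characters \cite{BCST,Cas}. Together with a descent they overlap with Theorem \ref{thm:general}, but their hypothesis on the conductor excludes $E_1$.

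From \cite{BT,Yin} we take the use of an auxiliary theta series, which goes back to \cite{BDP}, the Kronecker congruence, and the final division in a group ring. Those papers obtain indivisibility from a cubic identity that is special to $\ell=3$. We obtain it from Ihara's theorem on supersingular points, which was applied to Heegner points in \cite{BD,Cor,Vat}. This gives no control of the auxiliary series. We regain control by showing that the CM point is a theta value times a point which depends on only half of the data (Proposition \ref{prop:factor}). This is an analogue for points of the factorization of theta values by Rodriguez Villegas and Zagier \cite{RVZ}. Results of \cite{Yin} are used only when $\ell=3$.

\subsection*{Organization of the paper}
The theorems and the plan of the proof are in Section \ref{sec:main}. Section \ref{sec:param} builds the modular parametrizations, Section \ref{sec:factor} factors their CM values, and Section \ref{sec:red} reduces these values modulo $p$. The theorems are proved in Section \ref{sec:proof}. Section \ref{sec:example} contains the counterexample of order $6$.

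\subsection*{Use of AI}
This paper was produced by an AI system. No computer calculation enters the proofs or the example.

\section{The main results of this paper}\label{sec:main}

\subsection{The curves and the fields}
All number fields lie in $\C$. Let $E/\Q$ be an elliptic curve of conductor $N$ with complex multiplication by the maximal order $\OO$ of a field $K$ of discriminant $-D$. The class number of $K$ is one. Write $\OO_q=\OO\otimes\Z_q$, and let $\chi_K$ be the quadratic character of $K$. We identify $E(\C)$ with $\C/\Omega\OO$ by means of a N\'eron differential $\omega_E$.

The Hecke character of $E$ has the form $\psi((a))=\varepsilon(a)a$ for a character $\varepsilon:\widehat\OO^\times\to\OO^\times$. Its kernel $U$ is stable under conjugation. The theory of complex multiplication gives an isomorphism
\[
U\longrightarrow\Gal(K^{\rm ab}/K),\qquad u\longmapsto\sigma_u,
\]
where $\sigma_u$ multiplies torsion points of $E$ by $u$ and raises roots of unity to the power $u\bar u$. We regard Galois characters as characters of $U$. If $\xi$ is a ring class character, then $\psi\xi((a))=\varepsilon_\xi(a)a$, where $\varepsilon_\xi$ equals $\xi$ on $U$ and $\chi_K$ on $\widehat\Z^\times$. The function $L(\psi\xi,s)=L(\overline{\psi\xi},s)$ is that of a newform of weight two and trivial character.

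Let $p\ge5$ be a prime which is inert in $K$ and does not divide $N$. The group
\[
G=\OO_p^\times/(\Z_p+p\OO_p)^\times
\]
is cyclic of order $p+1$ and is a quotient of $U$ through $u\mapsto u_p$. The Galois group of the ring class field $H_p/K$ is the quotient of $G$ by the image of $\OO^\times$. Fix an element $\sigma$ of the inertia group $\OO_p^\times\subset U$ which generates $G$. For $n\mid[H_p:K]$, let $F_n$ be the intersection with $\mathbb R$ of the subextension of degree $n$ of $H_p/K$. It has degree $n$ over $\Q$.

\subsection{The CM points}
Let $\cH$ be the upper half plane. Let $\cM$ be the $\OO$-module of maps $\varphi:\cH\cup\mathbf P^1(\Q)\to E(\C)$ which come from a morphism $X(M)\to E$, for some $M$, and send every cusp to $O$. For $\tau\in K\cap\cH$ the point $\varphi(\tau)$ is algebraic.

\begin{lemma}\label{lem:GZ}
Let $\varphi\in\cM$, $\tau\in K\cap\cH$, and let $\xi$ be a ring class character. If $\varphi(\tau)$ has a nonzero component in the $\bar\xi$-eigenspace of $E(\overline\Q)\otimes_\OO\C$, then $L(\psi\xi,s)$ has a simple zero at $s=1$.
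\end{lemma}

\begin{proof}
The eigenspace is nonzero, so $L(\psi\xi,1)=0$ by Rubin's extension of the Coates--Wiles theorem \cite{Rub}.

A multiple of $\varphi$ is a sum of maps $\beta\circ\pi$. Here $\pi$ is a parametrization over $\Q$, by an adelic modular curve, of a simple abelian variety $A$ of $\mathrm{GL}_2$-type, it sends the cusps to $O$, and $\beta\in\Hom_{\overline\Q}(A,E)$. Decompose according to the embeddings $j:\operatorname{End}_\Q(A)\to\C$. The $j$-part of $\Hom(A,E)\otimes_\OO\C$ embeds in the $j$-part of the cotangent space of $A$. So it has dimension at most one, and $\Gal(\overline\Q/K)$ acts on it by a character $\mu$. By hypothesis there are $A,\pi,j$ for which this space is nonzero and the $j$-part of $\pi(\tau)$ has a nonzero $\bar\xi\bar\mu$-component.

By the Gross--Zagier formula of \cite[Theorem 1.2]{YZZ}, the nonvanishing of this component implies that the $L$-function over $K$ of $V_j(A)\otimes\xi\mu$ has a simple zero at the centre. Here $V_j(A)$ is the $j$-part of the Tate module. This two-dimensional representation has the quotient $\psi\xi$. Its $L$-function is therefore the product of $L(\psi\xi,s)$ and another entire Hecke $L$-function, and the lemma follows.
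\end{proof}

\subsection{The theorems}

\begin{theorem}\label{thm:main}
Let $E=E_1$ and let $p\equiv2\pmod3$ be an odd prime. For every nontrivial character $\chi$ of $\Gal(H_p/K)$ of prime power order,
\[
\operatorname{ord}_{s=1}L(\psi\chi,s)=1.
\]
For every prime power $n$ dividing $(p+1)/3$, the group $E_1(F_n)$ has rank $n-1$ and the Tate--Shafarevich group of $E_1/F_n$ is finite.
\end{theorem}

For $n=3$ we have $F_3=\Q(\sqrt[3]p)$, and we recover the fact that $p$ and $p^2$ are cube sums when $p\equiv8\pmod9$.

\begin{theorem}\label{thm:general}
Let $E$ be any curve as above, and let $\nu$ be a ring class character of conductor $c$ with $L(\psi\nu,1)\ne0$. Let $p\nmid 6cN$ be inert in $K$. Let $\mathcal X$ be the set of characters $\chi\ne1$ of $\Gal(H_p/K)$ with $\operatorname{ord}_{s=1}L(\psi\nu\chi,s)\neq1$. Then for every prime $\ell\mid p+1$ with $\ell\nmid2cN$,
\[
\prod_{\chi\in\mathcal X}\bigl(1-\chi(\sigma)\bigr)^2\quad\text{divides}\quad\frac{L(\psi\nu,1)}{\Omega}\quad\text{in }\ \overline\Z\otimes\Z_{(\ell)}.
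\]
In particular, if $L(\psi\nu,1)/\Omega$ is a unit at some prime above $\ell$, then $L(\psi\nu\chi,s)$ has a simple zero at $s=1$ for every $\chi\neq1$ of $\ell$-power order.
\end{theorem}

Here is the plan. Each $\ell$-integral Schwartz function $\phi$ gives an $\ell$-integral parametrization $\varphi_\phi$ (Proposition \ref{prop:param}). At a fixed CM point $\tau$, the reductions of the points $\varphi_\phi(\tau)$ generate the $\ell$-part of $E(\F_{p^2})$ (Proposition \ref{prop:ihara}). The factorization lets us assume that $\phi$ is an eigenvector of a certain torus, at the cost of a square root of the central value (Proposition \ref{prop:transfer}). Then $\varphi_\phi(\tau)$ is congruent, up to Frobenius, to a CM point of conductor $p$ with the required Galois action (Proposition \ref{prop:kron}). Every missing component of that point lowers the order of its reduction, and this gives the bound.

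\section{Theta series give integral parametrizations}\label{sec:param}

In Sections \ref{sec:param}--\ref{sec:red} we fix $E,\nu,p$ as in Theorem \ref{thm:general} and a prime $\ell\mid p+1$ with $\ell\nmid cN$. We allow $\ell=2$ only when $E=E_1$ and $\nu=1$. Put
\[
R=\overline\Z\otimes\Z_{(\ell)},\qquad \cE=E(\C)\otimes_\OO\C.
\]
The ring $R$ is a B\'ezout domain and is flat over $\OO$. Let $K'$ be the maximal abelian extension of $K$ unramified above $\ell$. For a prime $\mathfrak l\mid\ell$ of $K$, inertia at $\mathfrak l$ acts on $E[\mathfrak l]$ through the nontrivial group $(\OO/\mathfrak l)^\times$. Hence $E(K')[\ell]=0$, and
\begin{equation}\label{eq:inject}
E(K')\otimes_\OO R\longrightarrow\cE\quad\text{is injective.}
\end{equation}

\subsection{The Weil representation}
Let $\cS$ be the space of complex Schwartz functions on $\widehat K=K\otimes\A_f$. Put $e(z)=e^{2\pi iz}$, and define $e$ on $\A_f$ through $\A_f/\widehat\Z=\Q/\Z$. For $\phi\in\cS$ the series
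\[
\vartheta_\phi(z)=\sum_{x\in K}\phi(x)e(x\bar xz),\qquad
f_\phi(z)=\sum_{x\in K}\phi(x)\,\bar x\,e(x\bar xz)
\]
are a modular form of weight one and a cusp form of weight two. The Weil representation is a smooth right action of $\SL_2(\A_f)$ on $\cS$ such that $\vartheta_{\phi|g}=\vartheta_\phi|_1g$ and $f_{\phi|g}=f_\phi|_2g$ for $g\in\SL_2(\Q)$. If $\widehat\OO$ has volume one, it is given by
\[
\phi\big|\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)(x)=e(bx\bar x)\phi(x),\qquad
\phi\big|\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)(x)=\frac1{\sqrt{-D}}\int_{\widehat K}\phi(y)e(-\Tr x\bar y)\,dy.
\]
For $a\in\widehat\Z^\times$ we have $\phi|\operatorname{diag}(a^{-1},a)=\chi_K(a)\phi(a\,\cdot)$. Put $\delta_a=\operatorname{diag}(1,a)$. Let $u\in\widehat\OO^\times$, and let $\varsigma\in\operatorname{Aut}(\C)$ have cyclotomic character $\kappa$. Checking on the generators gives
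\begin{equation}\label{eq:conj}
(\phi|g)(u\,\cdot)=\phi(u\,\cdot)\big|\delta_{u\bar u}^{-1}g\delta_{u\bar u},\qquad
(\phi|g)^\varsigma=\phi^\varsigma\big|\delta_\kappa^{-1}g\delta_\kappa.
\end{equation}
So the pairs $(u,g)\in\widehat\OO^\times\times\mathrm{GL}_2(\A_f)$ with $\det g=u\bar u$ have a right action
\[
A(u,g)\phi=\phi(u\,\cdot)\big|\delta_{u\bar u}^{-1}g.
\]

Say that $\phi$ has \emph{level} $M$ if it is a function on $M^{-1}\widehat\OO/M\widehat\OO$ extended by zero. Let $\cS_R$ consist of the $R$-valued functions of level prime to $p\ell$. It is stable under $A(u,g)$ when $g$ is integral at $p$ and $\ell$, and this action does not depend on the components at $p$ and $\ell$.

Call $\phi$ \emph{rational} if it has values in $K^{\rm ab}$ and $\phi(x)^{\sigma_u}=\phi(ux)$ for all $u\in U$. By \eqref{eq:conj}, the operators $A(u,g)$ preserve rationality. The rational functions of level $M$ form the \'etale $K$-algebra attached to the Galois set $E[M^2]$, which is unramified at $\ell$ if $\ell\nmid M$. Hence the rational functions are a $K$-structure on $\cS$, and
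\[
\cS_R=\cS_0\otimes_\OO R,\qquad\text{where }\cS_0=\{\phi\in\cS_R:\phi\text{ is rational}\}.
\]

\subsection{The periods and the Galois action}
The next proof follows Hecke's computation of periods \cite{Hec}.

\begin{proposition}\label{prop:param}
For each $\phi\in\cS$ there is a unique $\varphi_\phi\in\cM\otimes_\OO\C$ with $\varphi_\phi^*\omega_E=2\pi if_\phi\,dz$. It satisfies $\varphi_{\phi|g}=\varphi_\phi\circ g$ for $g\in\SL_2(\Q)$. If $\phi$ is rational, then $m\varphi_\phi\in\cM$ for some integer $m\geq1$. If $\phi\in\cS_0$, we can take $m$ prime to $\ell$.
\end{proposition}

\begin{proof}
An element of $\cM$ is determined by the integrals of its differential between cusps, and these lie in $\Omega\OO$. So $\OO$-independent elements have $\C$-independent differentials. This proves uniqueness, which implies the formula for $\phi|g$.

For existence we may assume that $\phi$ is rational, of level $M$. Let $Z(t)$ be the value at $s=1$ of the continuation of $\sum\bar y|y|^{-2s}$, summed over the nonzero $y\in t+\Omega\OO$. The Mellin transform gives
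\begin{equation}\label{eq:period}
2\pi i\int_{i\infty}^0f_\phi\,dz=\frac\Omega M\sum_{x\in M^{-1}\OO/M\OO}\phi(x)Z(\Omega x/M).
\end{equation}
The function $Z$ is odd on $E(\C)$. Away from $O$ it differs from the Weierstrass zeta function by an $\mathbb R$-linear function. So if $P,P',P+P'$ are nonzero, the addition formula gives
\[
Z(P+P')-Z(P)-Z(P')=\mu+a_1/2.
\]
Here $\mu$ is the slope of the chord or tangent on a minimal Weierstrass model with coefficients $a_i$, and $\mu^2+a_1\mu-a_2=x(P)+x(P')+x(P+P')$. Let $P$ have order $k\geq3$. Summing over $P'=P,2P,\dots,(k-2)P$, the left side becomes $-kZ(P)$. Thus $Z$ is algebraic and Galois equivariant on torsion points. If $\ell\nmid k$, all the coordinates lie in $R$, so $Z(P)\in R$. For $\ell=2$ we use here that the model $y^2+y=x^3$ of $E_1$ has $a_1=0$.

It follows that \eqref{eq:period} lies in $\Omega K$, and in $\Omega(\OO\otimes\Z_{(\ell)})$ if $\phi\in\cS_0$. The same holds for the finitely many $\phi|g$ with $g\in\SL_2(\Z)$. Any two cusps are joined by a chain of $\SL_2(\Z)$-translates of the path from $i\infty$ to $0$. Hence $z\mapsto 2\pi im\int_{i\infty}^zf_\phi$ lies in $\cM$ for an integer $m$ as stated.
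\end{proof}

For $\tau\in K\cap\cH$ define $\iota_\tau:K\to M_2(\Q)$ by $\iota_\tau(a)\binom\tau1=a\binom\tau1$.

\begin{lemma}\label{lem:galois}
For $\phi\in\cS$ and $u\in U$ we have $\varphi_\phi(\tau)\in E(K^{\rm ab})\otimes_\OO\C$ and
\[
\varphi_\phi(\tau)^{\sigma_u}=\varphi_{A(u,\iota_\tau(u))\phi}(\tau).
\]
If $\phi\in\cS_R$ and $\Z_\ell\tau+\Z_\ell=\OO_\ell$, then $\varphi_\phi(\tau)\in E(K')\otimes_\OO R$.
\end{lemma}

\begin{proof}
By linearity we may take $\phi$ rational. The coordinates of $m\varphi_\phi$ are modular functions, whose expansions come from $f_\phi$ through the formal exponential of $E$. So applying $\sigma_u$ to their coefficients gives the coordinates of $m\varphi_{\phi(u\cdot)}$. The formula is now Shimura's reciprocity law \cite[Theorem 6.31]{Sh71}. If $\phi\in\cS_0$, the coordinates have level prime to $\ell$ and coefficients in $K'$. The same law then shows that the inertia groups above $\ell$ fix $m\varphi_\phi(\tau)$.
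\end{proof}

\section{The CM values factor}\label{sec:factor}

Let $d$ be the least positive integer in the conductor of $\psi\nu$. It is divisible by $D$ and prime to $p\ell$. Write $\OO=\Z\tau_K+\Z$ with $\tau_K\in\cH$, and from now on put
\[
\tau=(d/D)\tau_K .
\]
Then $\Z_q\tau+\Z_q=\OO_q$ for $q=p,\ell$.

\subsection{The factorization over \texorpdfstring{$\C$}{C}}
Let $W=K^2$ be the space of row vectors $w=(\alpha,\beta)$, with hermitian form $h(w,w')=\sqrt{-D}(\alpha\bar\beta'-\beta\bar\alpha')$ and symplectic form $\Tr(h/\sqrt{-D})$. The group $\SU(W)$ is $\SL_2$ over $\Q$. We identify $z\in\cH$ with the negative line through $(1,-z)$. The Heisenberg group of $W\otimes\A_f$ acts irreducibly on $\cS$ by
\[
\rho(\alpha,\beta)\phi(x)=e\bigl(\Tr(\bar x\beta)-\tfrac12\Tr(\bar\alpha\beta)\bigr)\phi(x-\alpha),
\]
and the formulas of Section \ref{sec:param} give
\begin{equation}\label{eq:heis}
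A(u,g)\rho(w)=\rho(u^{-1}wg)A(u,g).
\end{equation}
The space $W$ is the orthogonal sum of the positive line $W_1=K(1,-\bar\tau)$ and the negative line $W_2=K(1,-\tau)$. By the Stone--von Neumann theorem,
\[
\cS=\cT_1\otimes\cT_2,
\]
where $\cT_i$ is the Schr\"odinger representation of the Heisenberg group of $W_i\otimes\A_f$.

\begin{proposition}\label{prop:factor}
There are linear forms $\theta_i:\cT_i\to\C$ and a linear map $\Theta:\cT_2\to\cE$ such that, for all $s\in\cT_1$ and $t\in\cT_2$,
\[
\vartheta_{s\otimes t}(\tau)=\theta_1(s)\theta_2(t),\qquad
\varphi_{s\otimes t}(\tau)=\theta_1(s)\Theta(t).
\]
\end{proposition}

\begin{proof}
\emph{1. The theta distribution.}
We use the formalism of \cite{Weil}. For a hermitian space $V$ over $K$, let $\cT(V)$ and $\cF(V)$ be the smooth Schr\"odinger representations of its Heisenberg groups over $\A_f$ and $\mathbb R$. Let $\theta_V:\cT(V)\otimes\cF(V)\to\C$ be the theta distribution. All three turn orthogonal sums into tensor products. The metaplectic cover splits over $\SU(V)$ \cite{Kud}. So $\SU(V)(\A_f)$ acts on $\cT(V)$ and $\SU(V)(\mathbb R)$ acts on $\cF(V)$, and $\theta_V$ is invariant under $\SU(V)(\Q)$.

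For $V=W$, the space $\cF(W)$ consists of the Schwartz functions on $\C$, and $\theta_W$ is summation over $K$. The complexified Heisenberg algebras of $W_1$ and $W_2$ are generated by
\begin{align*}
a_1&=\partial_{\bar x}-2\pi i\tau x,& a_1^*&=\partial_x-2\pi i\bar\tau\bar x,\\
a_2&=\partial_x-2\pi i\tau\bar x,& a_2^*&=\partial_{\bar x}-2\pi i\bar\tau x.
\end{align*}
Hence $e(x\bar x\tau)=v_1\otimes v_2$, where $v_i\in\cF(W_i)$ is a vacuum vector, that is, $a_iv_i=0$. Also $a_1^*v_1\otimes v_2$ is a nonzero multiple of $\bar x\,e(x\bar x\tau)$. The first formula holds with $\theta_i=\theta_{W_i}(\,\cdot\otimes v_i)$. In particular $\theta_1\neq0$.

\emph{2. A one-form on the ball.}
The following construction goes back to Shimura \cite{Sh79}. Let $W_0$ be a second copy of $W_1$, with copies $v_0,a_0,a_0^*$ of the objects above. Put $V=W_0\oplus W_1\oplus W_2$ and $v=v_0\otimes v_1\otimes v_2$. Let $\mathbb B$ be the ball of negative lines in $V\otimes\mathbb R$. The planes $W_0\oplus W_2$ and $W_1\oplus W_2$ give two copies $\cH_0,\cH_1$ of $\cH$ in $\mathbb B$. They meet at the point $o$ given by $W_2$, which is $\tau$ in each copy.

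The holomorphic tangent space at $o$ is a subspace of the complexified Lie algebra of $\SU(V)$. It has a basis $X_0,X_1$ acting on $\cF(V)$ by $a_0^*a_2^*$ and $a_1^*a_2^*$. The conjugate vectors act by multiples of $a_0a_2$ and $a_1a_2$.

An element of the stabilizer of $o$ acts on the span of $a_0^*,a_1^*,a_2^*$ by a matrix $\operatorname{diag}(k,\det k)$ with $k\in\mathrm U(2)$. It multiplies $v$ by the square root $\det k$ of the determinant of this matrix. So the linear map $X_i\mapsto a_i^*v$ is equivariant for the stabilizer. Its image is killed by $a_0a_2$ and $a_1a_2$. Therefore, for $\Phi\in\cT(V)$, the formula
\[
\eta_\Phi(g_*X_i)=\theta_V(\Phi\otimes g\,a_i^*v)\qquad(g\in\SU(V)(\mathbb R))
\]
defines a holomorphic one-form on $\mathbb B$. We have $\gamma^*\eta_{\gamma\Phi}=\eta_\Phi$ for $\gamma\in\SU(V)(\Q)$.

The subgroup $\SL_2$ attached to $\cH_1$ acts trivially on the factors belonging to $W_0$, because it has no nontrivial characters. The same holds with the indices $0,1$ exchanged. By step 1, after multiplying all $\eta_\Phi$ by one nonzero constant we have
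\begin{equation}\label{eq:restrict}
\eta_{s'\otimes s\otimes t}|_{\cH_1}=\theta_1(s')\,2\pi if_{s\otimes t}\,dz,\qquad
\eta_{s'\otimes s\otimes t}|_{\cH_0}=\theta_1(s)\,2\pi if_{s'\otimes t}\,dz.
\end{equation}

\emph{3. A primitive with values in $\cE$.}
Let $\Gamma\subset\SU(V)(\Q)$ be a neat congruence subgroup fixing $\Phi$, and let $Y_\Gamma$ be the toroidal compactification of $\Gamma\backslash\mathbb B$. It is a smooth projective surface. Its boundary $\partial$ is a disjoint union of elliptic curves, and near each of them $Y_\Gamma$ is a disc bundle in a line bundle $\mathcal N$ of negative degree.

With a fibre coordinate $r$ and a base coordinate $y$, write $\eta_\Phi=\sum_nr^n(b_n(y)\,dr/r+c_n(y)\,dy)$. Then $b_n$ is a section of $\mathcal N^{-n}$, and so is $c_n$ once $b_n=0$. Hence both vanish for $n<0$, and $\eta_\Phi$ has at worst logarithmic poles. Its residues give a linear relation between the cohomology classes of the boundary curves. These classes are independent, since their intersection matrix is negative definite. So $\eta_\Phi$ is holomorphic on $Y_\Gamma$.

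For any smooth projective variety $Y$, the space $\Hom(\operatorname{Alb}Y,E)\otimes_\OO\C$ is a direct summand of $H^0(Y,\Omega^1)$. A functorial complement is given by the simple factors of $\operatorname{Alb}Y$ not isogenous to $E$. By projecting and evaluating, a one-form $\eta$ and a zero-cycle $C$ of degree zero give an element $\langle\eta,C\rangle\in\cE$. This pairing makes pull-back and push-forward adjoint.

Let $h_\Gamma$ be the self-intersection of the log canonical class $K_{Y_\Gamma}+\partial$, divided by its degree, which is positive. It is a rational zero-cycle class of degree one. The log canonical classes are compatible with pull-back, so the $h_\Gamma$ are compatible with push-forward. Hence
\[
J_\Phi(b)=\langle\eta_\Phi,[b]-h_\Gamma\rangle\qquad(b\in\mathbb B)
\]
does not depend on $\Gamma$. It is linear in $\Phi$, and $J_{\gamma\Phi}(\gamma b)=J_\Phi(b)$ for $\gamma\in\SU(V)(\Q)$.

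\emph{4. The two restrictions.}
Fix $s'$. The disc $\cH_1$ gives a morphism from a complete modular curve to $Y_\Gamma$. By \eqref{eq:restrict} and functoriality,
\[
c(\phi)=J_{s'\otimes\phi}(z)-\theta_1(s')\varphi_\phi(z)
\]
does not depend on $z\in\cH_1$. The linear map $c:\cS\to\cE$ is then invariant under $\SL_2(\Q)$, and so under $\SL_2(\A_f)$ by smoothness.

Regard $c$ as a function of the local component $\phi_p$. The norm form of $K\otimes\Q_p$ is anisotropic, so invariance under the upper unipotent group forces $c$ to factor through $\phi_p\mapsto\phi_p(0)$. But $\operatorname{diag}(p,p^{-1})$ multiplies $\phi_p(0)$ by a scalar of absolute value $p^{\pm1}$. Thus $c=0$.

The same argument applies to $\cH_0$. Evaluating at $o$ gives
\[
\theta_1(s')\varphi_{s\otimes t}(\tau)=J_{s'\otimes s\otimes t}(o)=\theta_1(s)\varphi_{s'\otimes t}(\tau).
\]
Choose $s'$ with $\theta_1(s')=1$ and put $\Theta(t)=\varphi_{s'\otimes t}(\tau)$.
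\end{proof}

\subsection{The factorization over \texorpdfstring{$R$}{R}}
Fix a prime $q_0\nmid p\ell$. The points $g\tau$ with $g\in\SL_2(\Z[1/q_0])$ represent all the curves joined to $\C/(\Z\tau+\Z)$ by an isogeny whose degree is an even power of $q_0$. In characteristic $p$ or $\ell$, any two supersingular curves are so joined, by strong approximation, and an ordinary curve is so joined to infinitely many curves. Moreover $\SL_2(\Z)$ is transitive on the fibres of $X(N)\to X(1)$. We obtain the following fact.
\begin{itemize}
\item[$(*)$] Let $q=p$ or $\ell$. Modulo a prime above $q$, the points $g\tau$ cover the supersingular locus of $X(N)$ if $q$ is inert in $K$, and they form an infinite set if $q$ splits.
\end{itemize}
Let $\one$ be the characteristic function of $\widehat\OO$, and put
\[
\lambda(\phi)=2\pi i\,\vartheta_\phi(\tau)/\Omega.
\]

\begin{lemma}\label{lem:integral}
There are $R$-submodules $T_i\subset\cT_i$ with $\cS_R=T_1\otimes_RT_2$. We have $\lambda(\cS_R)\subset R$, with equality if $\ell$ is odd.
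\end{lemma}

\begin{proof}
Let $q=p$ or $\ell$. Since $\tau-\bar\tau$ is a unit at $q$, the lattice $\OO_q^2$ is the direct sum of its intersections with $W_1\otimes\Q_q$ and $W_2\otimes\Q_q$. The characteristic function of $\OO_q$ spans a joint eigenspace of $\rho(\OO_q^2)$, so it is a pure tensor.

Away from $p\ell$, we pass to a Schr\"odinger model adapted to $W_1\oplus W_2$ by a rational symplectic transformation. This acts by a product of linear substitutions, multiplications by roots of unity and Fourier transforms. With suitable normalizations each of these permutes the $R$-valued Schwartz functions, because all primes other than $\ell$ are units in $R$. Taking the $R$-valued functions in the two new factors proves the first assertion.

The discriminant $(2\pi/\Omega)^{12}\Delta(\tau)$ of the lattice $\Omega(\Z\tau+\Z)$ is a unit in $R$, since this lattice has index prime to $\ell$ in $\Omega\OO$ and $E$ has good reduction at $\ell$. For $\phi\in\cS_R$, all $\SL_2(\Z)$-translates of $\vartheta_\phi^{12}/\Delta$ have Fourier coefficients in $R$. So this function is integral over $R[j]$, and $\lambda(\phi)\in R$.

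Suppose that $\ell$ is odd and that $\lambda(\cS_R)$ lies in a maximal ideal $\mathfrak m$. Then $\vartheta_{\one}\bmod\mathfrak m$ is a nonzero form of weight one on $X(N)$ which vanishes at all the points in $(*)$. This is impossible if $\ell$ splits. If $\ell$ is inert, the form is divisible by the Hasse invariant, which has weight $\ell-1>1$. This is also impossible.
\end{proof}

For $u\in\widehat\OO^\times$ put
\[
A_u=A(u,\iota_\tau(u)),\qquad B_u=A(\bar u,\iota_\tau(u)).
\]
The matrix $\iota_\tau(u)$ acts by $u$ on $W_1$ and by $\bar u$ on $W_2$. By \eqref{eq:heis} and Schur's lemma, $A_u$ acts only on the factor $\cT_2$, and $B_u$ only on $\cT_1$. Define
\[
\cS_R^\nu=\{\phi\in\cS_R:B_u\phi=\nu(u)\phi\text{ for all }u\in U\},\qquad I=\lambda(\cS_R^\nu).
\]
Thus $I$ is an ideal of $R$.

\begin{proposition}\label{prop:transfer}
\begin{enumerate}
\item For $\phi\in\cS_R$ and $b\in I$ there is $\phi_1\in\cS_R^\nu$ with $\varphi_{\phi_1}(\tau)=b\,\varphi_\phi(\tau)$ in $E(K')\otimes_\OO R$.
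\item If $E=E_1$ and $\nu=1$, then $I=R$.
\item If $\ell$ is odd, then $L(\psi\nu,1)/\Omega\in I^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $b=\lambda(\phi_0)$ with $\phi_0\in\cS_R^\nu$. Since $R$ is a B\'ezout domain, we can write
\begin{equation}\label{eq:rank}
\phi_0=\sum_is_i\otimes t_i\qquad(s_i\in T_1,\ t_i\in T_2)
\end{equation}
with both families linearly independent. Then $s_i\otimes T_2\subset\cS_R^\nu$ for each $i$. We may assume that $\phi=s\otimes t$ with $s\in T_1$ and $t\in T_2$. Put $\phi_1=\sum_i\lambda(s\otimes t_i)\,s_i\otimes t$, which lies in $\cS_R^\nu$. Proposition \ref{prop:factor} gives
\[
\varphi_{\phi_1}(\tau)=\frac{2\pi i}\Omega\sum_i\theta_1(s)\theta_2(t_i)\theta_1(s_i)\Theta(t)=\lambda(\phi_0)\varphi_\phi(\tau)
\]
in $\cE$. Now apply \eqref{eq:inject}.

(2) Here $\tau=\tau_K$, and $U$ consists of the $u\equiv1\pmod3$. Let $\phi_0$ be the characteristic function of $1/\sqrt{-3}+\widehat\OO$. It is fixed by the substitutions $x\mapsto\bar ux$ with $u\in U$, and by the principal congruence subgroup of level $3$. So it lies in $\cS_R^\nu$. We have $\vartheta_{\phi_0}(z)^{24}=3^{24}\Delta(3z)^3/\Delta(z)$ by \cite{BBG}. As in the proof of Lemma \ref{lem:integral}, the normalized discriminants at $\tau$ and $3\tau$ are units. Since $\ell\ne3$, it follows that $\lambda(\phi_0)$ is a unit.

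(3) We first express the central value through $\vartheta_{\one}$; compare \cite{Ros}. For a Schwartz function $\Psi$ on $\A_f^2$, let
\[
G_\Psi(z)=\sum_{(m,n)\in\Q^2\setminus\{0\}}\frac{\Psi(m,n)}{(mz+n)|mz+n|^{2s}}\bigg|_{s=0}.
\]
Let $\Psi_0(m,n)=\chi_K(n\bmod D)$ on $D\widehat\Z\times\widehat\Z$, and $\Psi_0=0$ elsewhere. Put $w_K=\#\OO^\times$. As $K$ has class number one, Hecke's identity reads $\vartheta_{\one}=(w_K\sqrt D/4\pi)G_{\Psi_0}$. Replacing $\one$ by $\one|g$ replaces $\Psi_0$ by $\Psi_0(\,\cdot\,g^{-1})$.

Identify $(m,n)$ with $\alpha=m\tau+n$. Then $\Psi_0$ is supported on $\widehat\Z+d\widehat\OO$ and is periodic modulo $d\widehat\OO$. Since $\Psi_0$ is invariant under $\delta_{u\bar u}$, the function attached to $B_u\one$ is $\Psi_0(u^{-1}\,\cdot)$. If a unit $u$ is congruent to an integer $a$ modulo $d$, then $\iota_\tau(u)\equiv a\pmod D$, so $B_u\one=\chi_K(a)\one=\varepsilon_\nu(u)\one$. We may therefore define
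\[
\phi_0=\sum_u\overline{\varepsilon_\nu(u)}\,B_u\one\in\cS_R^\nu,\qquad
\Psi=\sum_u\overline{\varepsilon_\nu(u)}\,\Psi_0(u^{-1}\,\cdot),
\]
where $u$ runs over $\widehat\OO^\times/(\widehat\Z+d\widehat\OO)^\times$.

The function $\Psi$ on $\OO/d\OO$ satisfies $\Psi(1)=1$ and $\Psi(u\alpha)=\overline{\varepsilon_\nu(u)}\Psi(\alpha)$. It vanishes on multiples of a ramified prime, because $\Psi_0$ does. It vanishes on multiples of any other prime dividing $d$, because $d$ is the exact conductor of $\varepsilon_\nu$ at that prime. Hence $G_\Psi(\tau)=w_KL(\overline{\psi\nu},1)$, and
\[
\lambda(\phi_0)=\tfrac12w_K^2\sqrt{-D}\;L(\psi\nu,1)/\Omega.
\]
The constant is a unit in $R$. It remains to show that $\lambda(\phi_0)\in I^2$.

The involution $\phi(x)\mapsto\phi(\bar x)$ commutes with $\SL_2(\A_f)$. It preserves $\lambda$, fixes $\phi_0$, and interchanges $A_u$ and $B_u$. So $\phi_0$ is also a $\nu$-eigenvector of the $A_u$, and $\lambda$ maps all such eigenvectors in $\cS_R$ into $I$. Write $\phi_0$ as in \eqref{eq:rank}. Then $\lambda(s_i\otimes T_2)\subset I$ and $\lambda(T_1\otimes t_i)\subset I$. For $s\in T_1$ and $t\in T_2$ we get
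\[
\lambda(\phi_0)\lambda(s\otimes t)=\sum_i\lambda(s_i\otimes t)\lambda(s\otimes t_i)\in I^2.
\]
The numbers $\lambda(s\otimes t)$ generate $R$ by Lemma \ref{lem:integral}, and this proves (3).
\end{proof}

\section{The reduction of the CM points at \texorpdfstring{$p$}{p}}\label{sec:red}

Fix a prime $\mathfrak P$ of $\overline\Q$ above $p$. A tilde denotes reduction modulo $\mathfrak P$, extended $R$-linearly to $E(K')\otimes_\OO R$. The curve $\widetilde E$ is supersingular, and $\widetilde E(\F_{p^2})=\widetilde E[p+1]\simeq\OO/(p+1)$.

\subsection{The reductions generate}
For $N\geq3$ prime to $p$, the connected curve $X(N)$ in characteristic $p$ has a model $X$ over $\F_{p^2}$ which covers $X_0(N)$ and on which every supersingular point is rational. Ihara's theorem \cite{Ih} states that a finite \'etale covering of $X$ is trivial if every supersingular point splits completely in it.

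\begin{proposition}\label{prop:ihara}
The $R$-module spanned by the points $\widetilde{\varphi_\phi(\tau)}$, $\phi\in\cS_R$, contains $\widetilde E(\F_{p^2})\otimes_\OO R\simeq R/(p+1)$.
\end{proposition}

\begin{proof}
Let $\phi_E\in\cS_0$ be the characteristic function of the classes $x\in(\OO/N\OO)^\times$ with $\varepsilon(x)=1$. Then $f_{\phi_E}$ is the newform of $E$. Choose $m$ prime to $\ell$ with $\varphi=m\varphi_{\phi_E}\in\cM$. This map factors through $X_0(N)$ and is defined over $\Q$, so it gives $\widetilde\varphi:X\to\widetilde E$ over $\F_{p^2}$. For $g\in\SL_2(\Z[1/q_0])$ we have $\phi_E|g\in\cS_R$ and $\varphi(g\tau)=m\varphi_{\phi_E|g}(\tau)$. By $(*)$, our module contains the images of all supersingular points of $X$.

It suffices to show that these images do not all lie in $[\pi]\widetilde E(\F_{p^2})$, for any prime element $\pi\mid\ell$ of $\OO$. Suppose that they do. The kernel of $[\pi]$ is rational over $\F_{p^2}$. So every supersingular point splits completely in the pull-back of the covering $[\pi]$ by $\widetilde\varphi$, and this pull-back is trivial by Ihara's theorem. Since $X(N)$ is smooth and proper at $p$, the pull-back is also trivial over $\overline\Q$.

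Thus $\varphi=[\pi]\circ\varphi_1$ for a morphism $\varphi_1:X(N)\to E$. Both curves have good reduction at $\ell$, so $\varphi_1$ extends to their smooth models, and $\varphi_1^*\omega_E$ has an $\ell$-integral Fourier expansion. But its first coefficient is $m/\pi$, a contradiction.
\end{proof}

\subsection{The passage to conductor \texorpdfstring{$p$}{p}}
The $p$-power Frobenius $\Fr$ of $\widetilde E$ satisfies $\Fr\circ[a]=[\bar a]\circ\Fr$. We extend it to a bijection of $\widetilde E(\overline\F_p)\otimes_\OO R$ by complex conjugation on $R$.

\begin{proposition}\label{prop:kron}
For $\phi\in\cS_R^\nu$ there is $\phi'\in\cS_R$ such that the point $P=\varphi_{\phi'}(p\tau)\in E(K')\otimes_\OO R$ satisfies
\[
\widetilde P=\Fr\bigl(\widetilde{\varphi_\phi(\tau)}\bigr),\qquad
P^{\sigma_u}=\bar\nu(u)P\quad\text{for }u\in\ker(U\to G).
\]
\end{proposition}

\begin{proof}
Let $\varsigma\in\Gal(\overline\Q/\Q)$ be a Frobenius element at $\mathfrak P$. It acts on $K$ by conjugation and conjugates $\sigma_u$ to $\sigma_{\bar u}$. Its cyclotomic character $\kappa$ equals $p$ at all primes other than $p$. For $\phi\in\cS_0$ put
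\[
\phi'(x)=\phi(\bar x)^\varsigma.
\]
Then $\phi'\in\cS_0$, and $f_{\phi'}$ is obtained by applying $\varsigma$ to the coefficients of $f_\phi$. Extend $\phi\mapsto\phi'$ to $\cS_R=\cS_0\otimes_\OO R$ by complex conjugation on $R$.

We prove the first formula for all $\phi\in\cS_R$, and may assume $\phi\in\cS_0$. Then $m\varphi_\phi$ is a morphism $X(M)\to E$ with $\ell\nmid m$ and $p\nmid M$. Use the model of $X(M)$ over $\Z[1/M]$ with level structure $\mu_M\times\Z/M$. Galois conjugation on this model is conjugation of Fourier coefficients, so the $\varsigma$-conjugate of $m\varphi_\phi$ is $m\varphi_{\phi'}$.

The $p$-th power map $\C^\times/e(\tau)^\Z\to\C^\times/e(p\tau)^\Z$ is an isogeny of degree $p$, and it acts on level structures by $(\zeta,a)\mapsto(\zeta^p,a)$. The reductions are supersingular, so it reduces to the relative Frobenius, which acts on level structures in the same way. Hence $\widetilde{p\tau}$ is the Frobenius image of $\widetilde\tau$ on $X(M)$. This is the Kronecker congruence. Our morphisms extend to the smooth models at $\mathfrak P$, and the first formula follows.

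For the second formula, \eqref{eq:conj} gives
\[
(B_u\phi)'=A\bigl(u,\delta_\kappa^{-1}\iota_\tau(u)\delta_\kappa\bigr)\phi',
\]
first on $\cS_0$ and then on $\cS_R$. If $u_p=1$, the matrix on the right is $\iota_{p\tau}(u)$. For $\phi\in\cS_R^\nu$ the left side is $\bar\nu(u)\phi'$, and Lemma \ref{lem:galois} gives the claim. If instead $u\in(\Z_p+p\OO_p)^\times$ is concentrated at $p$, then $\iota_{p\tau}(u)\in\mathrm{GL}_2(\Z_p)$. So $\sigma_u$ fixes $P$, while $\nu(u)=1$. These two kinds of elements generate $\ker(U\to G)$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

Let $\mathcal X$ be as in Theorem \ref{thm:general}, and put $\Pi=\prod_{\chi\in\mathcal X}(1-\chi(\sigma))$.

\begin{proposition}\label{prop:divide}
Under the assumptions of Section \ref{sec:param}, we have $I\subset\Pi R$.
\end{proposition}

\begin{proof}
Let $\phi\in\cS_R^\nu$ and let $P$ be the point of Proposition \ref{prop:kron}. In $\cE$ it is a sum of Galois eigenvectors $P_\chi$ with characters $\bar\nu\bar\chi$, where $\chi$ runs over the characters of $G$. By Lemma \ref{lem:GZ}, we have $P_\chi=0$ for $\chi=1$ and for $\chi\in\mathcal X$. Put
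\[
Q(T)=\prod_{\chi\notin\mathcal X\cup\{1\}}\bigl(T-\bar\chi(\sigma)\bigr)\in R[T],
\qquad\text{so that}\qquad\overline{Q(1)}=\frac{p+1}\Pi.
\]
Since $\nu(\sigma)=1$, we have $Q(\sigma)P=0$ in $\cE$, and hence in $E(K')\otimes_\OO R$ by \eqref{eq:inject}. As $\sigma$ lies in the inertia group at $p$, reduction gives $Q(1)\widetilde P=0$. By Proposition \ref{prop:kron}, $(p+1)/\Pi$ kills $\widetilde{\varphi_\phi(\tau)}$.

This holds for every $\phi\in\cS_R^\nu$. By Proposition \ref{prop:transfer}(1), the ideal $I(p+1)/\Pi$ kills $\widetilde{\varphi_\phi(\tau)}$ for every $\phi\in\cS_R$. By Proposition \ref{prop:ihara}, this ideal is contained in $(p+1)R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Propositions \ref{prop:transfer}(3) and \ref{prop:divide} give $L(\psi\nu,1)/\Omega\in\Pi^2R$. If $\chi\ne1$ has $\ell$-power order, then $1-\chi(\sigma)$ lies in every prime above $\ell$. This gives the last assertion.
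\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Recall that $L(E_1,1)\neq0$ and $E_1(K)=E_1[3]$. Let $\chi$ have order $\ell^k>1$.

\emph{1. The case $\ell\ne3$.} By Propositions \ref{prop:transfer}(2) and \ref{prop:divide}, $\Pi$ is a unit in $R$. Since $1-\chi(\sigma)$ is not a unit, $\chi\notin\mathcal X$.

\emph{2. The case $\ell=3$.} Now $p\equiv8\pmod9$. Yin constructs a CM value of a modular parametrization of a cubic twist $E_\varpi$. Let $P$ be its image under the isomorphism $(x,y)\mapsto(x/\varpi^{2/3},y/\varpi)$ onto $E_1$. By \cite[Section 2.2 and Proposition 4.4]{Yin},
\[
P\in E_1(H_p),\qquad z_0=\Tr_{H_p/K}P\in E_1[3]\setminus E_1[\sqrt{-3}];
\]
see also \cite{BT}. By the Manin--Drinfeld theorem a multiple of this parametrization lies in $\cM$, so Lemma \ref{lem:GZ} applies to $P$.

The minimal polynomial of $\bar\chi(\sigma)$ over $K$ is $Q_1(T)=T^{3^{k-1}}-\zeta$, where $\zeta$ is a primitive cube root of unity. Write
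\[
\frac{T^{(p+1)/3}-1}{T-1}=Q_1(T)Q_2(T),\qquad Q_2\in\OO[T],
\]
and put $z=Q_2(\sigma)P$. Then $Q_1(\sigma)z=z_0$.

Suppose that $z$ is torsion. Its $3$-primary part $z'$ is unramified at $p$, while $H_p/K$ is totally ramified at $p$. So $z'\in E_1(K)=E_1[3]$, and $z_0=[1-\zeta]z'$ is killed by $\sqrt{-3}$. This is false. Hence $z$ is a nonzero vector of $E_1(H_p)\otimes\Q$ killed by $Q_1(\sigma)$. As $Q_1$ is irreducible over $K$, the vector $z$ has a nonzero component for each root of $Q_1$. So $P$ has a nonzero $\bar\chi$-component, and Lemma \ref{lem:GZ} gives the simple zero.

\emph{3. The rank.} The Artin formalism gives
\[
L(E_1/F_n,s)=\prod_{\chi^n=1}L(\psi\chi,s).
\]
By Faltings' isogeny theorem, the restriction of scalars of $E_1$ from $F_n$ to $\Q$ is isogenous to the product of the abelian varieties attached to the Galois orbits of these newforms. If a newform with trivial character has analytic rank at most one, its abelian variety has the predicted rank and a finite Tate--Shafarevich group, by Gross--Zagier and Kolyvagin--Logachev \cite{KL}. One factor above is nonzero at $s=1$, and each of the other $n-1$ has a simple zero. This completes the proof.
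\end{proof}

\section{The example \texorpdfstring{$p=2213$}{p=2213}}\label{sec:example}

The prime $p=2213$ has $(p+1)/3=2\cdot9\cdot41$. Theorem \ref{thm:main} gives a simple zero for every character of order $2$, $3$, $9$ or $41$. For instance, $E_1$ has rank $8$ over $F_9$ and rank $40$ over $F_{41}$. We show that the theorem fails for order $6$.

The field $H_p$ contains $\sqrt p$ and $\sqrt[3]p$. So the sextic twist
\[
C:\quad y^2=x^3+\frac{2213}4
\]
of $E_1$ has Hecke character $\psi\chi$, for a character $\chi$ of $\Gal(H_p/K)$ of order $6$. It has the rational points
\[
S=\Bigl(-1,\frac{47}2\Bigr),\qquad T=\Bigl(-7,\frac{29}2\Bigr).
\]
The group $C(\F_{29})$ has order $30$, and $T$ reduces to its point of order $2$. So $T\notin2C(\Q)$. The group $C(\F_5)$ has order $6$. In it $T$ reduces to $(3,2)$, of order $3$, and $S$ reduces to $(4,1)$, of order $6$. So neither $S$ nor $S+T$ lies in $2C(\Q)$.

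Since $C$ has no rational point of order $2$, its rank is at least two. By the theorem of Gross--Zagier and Kolyvagin, $\operatorname{ord}_{s=1}L(\psi\chi,s)\ge2$.

\end{document}
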